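\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts, amsmath, amsthm, amssymb, algorithm, algpseudocode, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\DeclareMathOperator*{\avg}{avg}

\title{A Bicriteria PTAS for Low Rank Approximation\\ in Every Monotone Column-Symmetric Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study low rank approximation of an $n\times d$ matrix $A$ when the error is measured in a norm $N$ that is available only through an evaluation oracle. Suppose that $N$ is monotone in the absolute values of the entries and does not depend on the order of the columns. For every fixed $\delta>0$, we give an algorithm that runs in $\poly(nd/\eps)$ time, for all $k$, and returns a matrix $\widehat A$ of rank $k^{5+\delta}\cdot\poly(\log(nd)/\eps)$ with
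$$N(A-\widehat A)\le(1+\eps)\min_{\mathrm{rank}(L)\le k}N(A-L).$$
The exponents do not depend on the norm. The theorem covers all entrywise $\ell_p$, Orlicz, top-$t$ and ordered norms, as well as norms that treat each row differently. It extends to all cascades of two monotone norms, with no symmetry at all. For the entrywise $\ell_1$ norm, Mahankali and Woodruff obtained either an $\widetilde O(\sqrt k)$-approximation in polynomial time or a $(1+\eps)$-approximation in $2^{\poly(k/\eps)}+\poly(nd)$ time.

We also show that monotonicity cannot be dropped. For the sum of the column errors in an arbitrary norm, column sampling gives an $O(\sqrt k\log d)$-approximation. We prove that every algorithm making $Q$ oracle calls has approximation factor $\Omega(\sqrt{k/\log(nQ)})$ on $n\times n$ inputs, even if its output may have rank $n/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

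In low rank approximation we are given $A\in\R^{n\times d}$, whose columns we think of as data points, together with an integer $k\geq 1$ and a norm $N$. We want a matrix of small rank whose distance to $A$ is comparable to
$$\OPT=\min_{\mathrm{rank}(L)\le k}N(A-L).$$
The singular value decomposition (SVD) solves this problem for the Frobenius norm. Applications often call for other norms. The entrywise $\ell_1$ norm and the Huber loss discount outliers, the $\ell_\infty$ norm and the sum of the $t$ largest errors control the worst entries, and the largest column error asks that every data point be fitted well.

These problems are much harder. The $\ell_1$ problem is NP-hard \cite{GV18}, and for $1<p<2$ there is no polynomial time constant factor approximation in $\ell_p$ under the Small Set Expansion Hypothesis \cite{BBBKLW19}. It is therefore standard to allow \emph{bicriteria} algorithms, whose output may have rank $\poly(k\log(nd))$.

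The main polynomial time technique is column subset selection \cite{SWZ17,CGKLPW17,SWZ19,MW21,WY23}. Mahankali and Woodruff \cite{MW21} showed that it gives an $\widetilde O(\sqrt k)$-approximation in $\ell_1$, and no set of $\poly(k)$ columns can do substantially better \cite{SWZ17}. They also asked for which ranks a $(1+\eps)$-approximation can be found in polynomial time, and gave an algorithm with output rank $3k$ that is polynomial for $k\le(\log n)^c$, where $c$ is a small constant. Other approximation schemes are tied to particular norms. The scheme of \cite{BBBKLW19} uses $p$-stable variables and needs $p<2$. The scheme of Anderson, Bakshi and Hopkins \cite{ABH26} needs $p$ to be an even integer. Both take $(nd)^{\poly(k/\eps)}$ time. Woodruff and Yasuda \cite{WY23}, building on \cite{BRW21}, obtain a polynomial time bicriteria scheme for $2<p<\infty$, with a rank whose exponent grows with $p$. For general losses, the algorithms of \cite{SWZ19,WY23} lose a power of $k$ in the error.

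In nearest neighbor search \cite{ANNRW17}, clustering \cite{CS19} and regression \cite{SWYZZ19}, a single algorithm is now known to handle all symmetric norms. This suggests the following question.
\begin{center}
{\it {\bf Question 1:} For which norms can a $(1+\eps)$-approximation of rank $\poly(k\log(nd)/\eps)$ be found in polynomial time, for all $k$?}
\end{center}
The $\sqrt k$ lower bound of \cite{SWZ17} applies to one family of algorithms only, which leads to a second question.
\begin{center}
{\it {\bf Question 2:} Are there norms for which the factor $\sqrt k$ of column subset selection is the best that any efficient algorithm can achieve?}
\end{center}

\subsection{Our Results}

\subsubsection{A $(1+\eps)$-Approximation for Monotone Norms}

A norm $N$ is \emph{monotone} if $N(E)\le N(F)$ whenever $|E_{ij}|\le|F_{ij}|$ for all $i,j$. It is \emph{column-symmetric} if permuting the columns of $E$ does not change $N(E)$. In words, larger errors cost more, and the order of the data points is irrelevant. We show that these two properties are enough for Question 1.

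\begin{theorem}[Main Theorem]\label{thm:main}
Fix $\delta\in(0,1]$. Let $N$ be a norm on $\R^{n\times d}$, given by an evaluation oracle, such that either
\begin{enumerate}
\item $N$ is monotone and column-symmetric, or
\item $N(E)=\|(\|E_1\|_X,\dots,\|E_d\|_X)\|_Y$, where $E_j$ is the $j$-th column of $E$ and $\|\cdot\|_X,\|\cdot\|_Y$ are monotone norms.
\end{enumerate}
Given $A$, $k$ and $\eps\in(0,1)$, a randomized algorithm running in $\poly(nd/\eps)$ time returns, with probability $0.99$, a matrix $\widehat A$ with
$$N(A-\widehat A)\le(1+\eps)\OPT\qquad\text{and}\qquad \mathrm{rank}(\widehat A)\le k^{5+\delta}\,\eps^{-15}\,(\log(4nd))^{O(1/\delta)}.$$
\end{theorem}

The same holds with rows and columns exchanged. Case 1 includes every symmetric norm of the $nd$ entries. It also allows each row to have its own weight and its own symmetric loss, with the row losses combined by an arbitrary monotone norm. Taking $\|\cdot\|_Y=\|\cdot\|_\infty$ in case 2 gives subspaces that nearly attain the Kolmogorov $k$-width of a finite set in any finite-dimensional Banach lattice. The theorem also applies to convex losses that are not norms, such as the Huber loss (Corollary~\ref{cor:loss}). Table~\ref{tab} compares it with earlier work.

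\begin{table}[h]
\centering\small
\begin{tabular}{|c c c c c|}
\hline
Paper & Error Measure & Factor & Output Rank & Time\\
\hline
\cite{MW21} & $\ell_p$, $1\le p<2$ & $\widetilde O(k^{1/p-1/2})$ & $\widetilde O(k)\log d$ & $\poly(nd)$\\
\cite{MW21} & $\ell_p$, $1\le p<2$ & $1+\eps$ & $3k$ & $2^{\poly(k/\eps)}+\poly(nd)$\\
\cite{ABH26} & $\ell_p$, $p$ even & $1+\eps$ & $k$ & $(nd)^{\poly(k/\eps)}$\\
\cite{WY23} & $\ell_p$, $2<p<\infty$ & $1+\eps$ & $\widetilde O(k^{p/2-2/p+1}\eps^{-1-2/p}\log d)$ & $\poly(nd/\eps)$\\
\cite{WY23} & Huber & $O(k)$ & $\widetilde O(k)\log d$ & $\poly(nd)$\\
\hline
This paper & all of Theorem~\ref{thm:main} & $1+\eps$ & $k^{5+\delta}\poly(\log(nd)/\eps)$ & $\poly(nd/\eps)$\\
\hline
\end{tabular}
\caption{Algorithms for low rank approximation. Our contribution is one guarantee for all of these error measures and many others. For a specific norm a specialized method can have smaller rank, as \cite{WY23} does for moderate $p>2$.}
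\label{tab}
\end{table}

\subsubsection{Column Subset Selection Is Optimal for General Norms}

Let $N(E)=\sum_j\|E_j\|$, where $\|\cdot\|$ is an arbitrary norm on $\R^n$. Such an $N$ is column-symmetric but need not be monotone. Column sampling gives an $O(\sqrt k\log d)$-approximation of rank $O(k\log d)$ for every such $N$ (Theorem~\ref{thm:css}). We answer Question 2 in the oracle model with a nearly matching, unconditional lower bound.

\begin{theorem}[Lower Bound Without Monotonicity]\label{thm:lb}
Consider a randomized algorithm that is given $k$ and $A=I_n$, evaluates $N(E)=\sum_j\|E_j\|$ at most $Q$ times, and outputs a matrix $\widehat A$ of rank at most $n/2$. There is a norm $\|\cdot\|$ for which, with probability at least $0.9$,
$$N(A-\widehat A)\ge\sqrt{\frac{k}{32\ln(40n^2(Q+1))}}\cdot\OPT.$$
\end{theorem}

So for general norms no polynomial increase in the rank helps, and a constant factor requires $2^{\Omega(k)}/n^2$ evaluations.

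We leave several questions open. Our exponents are not optimized, and we do not determine the best factor achievable with rank exactly $k$ or rank $\widetilde O(k)$. We also prove nothing about monotone norms in full generality. That class contains arbitrarily weighted low rank approximation, and hence matrix completion.

\subsection{Our Techniques}

\paragraph{Background: The $\ell_\infty$ Norm.}
A rank-$k$ matrix with entries in $[-1,1]$ has factorization norm $\gamma_2$ at most $\sqrt k$. One can optimize over the $\gamma_2$ ball by semidefinite programming, and then round to low rank by a random projection with small error in every entry. This method was developed for approximate rank \cite{LS09,ALSV13}.

In another norm, a uniform entrywise error is too expensive. We need an \emph{envelope} $W$: a nonnegative matrix, made of a few rank-one blocks, such that $N(W)$ is small and some near-optimal solution has the form $W\circ M$ with $\gamma_2(M)$ small. Rounding $M$ then costs a small multiple of $N(W)$. The difficulty is to find $W$. The relevant set of envelopes is not convex, and the algorithm sees $N$ only through an oracle.

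\paragraph{Gauges.}
By Lozanovskii's factorization theorem \cite{Loz69}, a monotone norm dominates a weighted $\ell_1$ norm that is tight at one point. We observe that for a column-symmetric norm, the weights on any rectangle $R\times C$ can be taken to have \emph{rank one}. Dividing by them preserves rank, and makes the error of the optimum small on average. This is the only property of $N$, besides monotonicity, that we use. It lets us run $\ell_1$ column sampling on a rectangle and obtain a good fit outside a few rows and columns. A recursion on those rows and columns gives a $\poly(k\log(nd))$-approximation.

\paragraph{Learning the Envelope.}
As in \cite{SWZ17,BBBKLW19,MW21}, we subtract this first approximation and work with the residual. Given a dual vector $Y$, the row and column marginals of $|Y|\circ|A|$ determine an envelope $V(Y)$ that captures almost all of the optimum \emph{as measured by $Y$}. One could answer each $Y$ with its own envelope, inside a primal-dual method. But such a method takes $\poly(nd)$ steps, and the average of that many answers has high rank.

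Instead we fix an envelope $W$ and let the primal player cheat: it may erase, for free, every entry at which $V(Y)>2W$. With this help it does as well as the optimum. Afterwards a greedy set cover finds a few of the envelopes $V(Y)$ that account for every entry that was erased often, and we merge them into $W$. An entry can double only logarithmically many times. So after a few phases every entry has been erased only rarely on average, and the average solution is nearly honest.

\paragraph{Reducing the Rank.}
The resulting additive error guarantee is expensive in terms of the accuracy. We therefore let each run fall back on the previous, still unrounded, solution wherever the optimum is not captured. A constant number of runs at low accuracy then suffices, and we round only once.

\paragraph{Lower Bound.}
We attach $2n$ spikes to the Euclidean ball, in the directions of the columns of $\pm(I-\Pi^T\Pi)$ for a Gaussian $k\times n$ matrix $\Pi$. This makes $\Pi^T\Pi$ a good approximation to $I$, while every fixed vector almost certainly keeps its Euclidean norm. Hiding a body from an oracle in this way is in the spirit of \cite{BF87}.

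\subsection{Paper Outline}
Section~\ref{sec:prelim} introduces gauges and the other tools. Section~\ref{sec:init} gives the initial approximation, and Section~\ref{sec:ptas} proves Theorem~\ref{thm:main}. Appendix~\ref{app:lb} proves Theorem~\ref{thm:lb}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Model}

Absolute values, inequalities, products $E\circ F$ and quotients $E/F$ of matrices are entrywise, as are the norms $\|E\|_1$ and $\|E\|_\infty$. A \emph{rectangle} is a set $R\times C\subseteq[n]\times[d]$. We write $\one_T$ for the indicator of $T$, and extend a matrix defined on a rectangle by zeros. Let $\calB=\{Y:\langle Y,E\rangle\le N(E)\text{ for all }E\}$ be the dual unit ball. If $N$ is monotone, then
\begin{equation}\label{eq:dual}
\langle|Y|,|E|\rangle\le N(E)\qquad\text{for all }Y\in\calB\text{ and all }E.
\end{equation}

We count arithmetic operations on real numbers and oracle calls, and we allow the SVD as a primitive. After the normalization in Section~\ref{sec:gauge}, the convex programs in our main algorithm have well-rounded feasible sets and polynomially bounded data. The ellipsoid method solves them to any inverse polynomial accuracy in polynomial time, and this includes programs over $\calB$ \cite{GLS88}. We describe these solutions as exact and leave explicit slack for their errors.

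\subsection{Gauges}\label{sec:gauge}

\begin{definition}[Gauge]
Let $N$ be monotone and $\kappa\ge1$. A \emph{gauge} of a nonempty rectangle $T$ is a rank-one matrix $\Lambda$, positive on $T$ and zero elsewhere, such that
$$N(\Lambda)\le1\qquad\text{and}\qquad\avg_{(i,j)\in T}\frac{|E_{ij}|}{\Lambda_{ij}}\le\kappa N(E)\quad\text{for all }E.$$
We call $N$ \emph{$\kappa$-rectangular} if a gauge of any given rectangle can be computed in polynomial time.
\end{definition}

\begin{lemma}[Lozanovskii Weights \cite{Loz69}]\label{lem:loz}
Given a monotone norm on $\R^m$, we can compute a positive vector $f$ with $\|f\|\le1$ and $\avg_i|x_i|/f_i\le2\|x\|$ for all $x$.
\end{lemma}
\begin{proof}
Rescale the coordinates so that $\|e_i\|=1$. The unit ball then lies between the $\ell_1$ and $\ell_\infty$ balls. Let $f^*$ maximize $\sum_i\ln f_i$ over its positive part. First-order optimality in the direction $|x|/\|x\|-f^*$ gives $\avg_i|x_i|/f_i^*\le\|x\|$. In particular $f_i^*\ge1/m$.

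Compute a feasible $f$ whose objective is within $1/10$ of the maximum, and put $t_i=f_i/f_i^*$. Then $\sum_it_i\le m$ and $\sum_i\ln t_i\ge-1/10$. So the nonnegative numbers $t_i-1-\ln t_i$ sum to at most $1/10$, which forces $t_i\ge1/2$ for every $i$.
\end{proof}

\begin{lemma}[Existence of Gauges]\label{lem:gauge}
The norms in Theorem~\ref{thm:main} are $4$-rectangular.
\end{lemma}
\begin{proof}
Fix $R\times C$. In case 1, apply Lemma~\ref{lem:loz} to the norm $x\mapsto N(x\one_C^T)$ on $\R^R$, and let $\Lambda=f\one_C^T$. Given $E$, put $x_i=\avg_{j\in C}|E_{ij}|$ for $i\in R$. The matrix $x\one_C^T$ is the average of $|E|\circ\one_{R\times C}$ over all permutations of the columns in $C$, so its norm is at most $N(E)$. Hence $\avg_{R\times C}|E|/\Lambda=\avg_ix_i/f_i\le2N(E)$.

In case 2, apply Lemma~\ref{lem:loz} to $\|\cdot\|_X$ on $\R^R$ and to $\|\cdot\|_Y$ on $\R^C$. Both can be evaluated, up to scaling, by applying $N$ to a single column or row. We obtain $f$ and $g$, and let $\Lambda=fg^T$. Then $N(\Lambda)\le1$ and $\avg_{R\times C}|E|/\Lambda\le\avg_{j\in C}2\|E_j\|_X/g_j\le4N(E)$.
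\end{proof}

\paragraph{Normalization.}
From now on $N$ is $\kappa$-rectangular. Set
$$\Delta=\kappa nd,\qquad\ell=\lceil\log_2\Delta\rceil+2.$$
Let $\Lambda_0$ be a gauge of $[n]\times[d]$. Replace $A$ by $A/\Lambda_0$, the norm by $E\mapsto N(\Lambda_0\circ E)$, and each gauge $\Lambda$ by $\Lambda/\Lambda_0$. This rescales rows and columns, so it preserves ranks. Now
\begin{equation}\label{eq:norm}
\|E\|_1/\Delta\le N(E)\le\|E\|_\infty,\qquad\text{and the nonzero entries of every gauge lie in }[1/\Delta,\Delta].
\end{equation}
For the last claim, use $\Lambda_{ij}\le\Delta N(\Lambda)$, and apply the definition of a gauge to $E=e_ie_j^T$.

Let $\sigma$ be the Frobenius error of the rank-$k$ SVD of $A$. If $\sigma=0$ we output $A$. Otherwise \eqref{eq:norm} gives $\sigma/\Delta\le\OPT\le\sigma$. By trying $\ell$ scalings of $A$ and keeping the best output, we may assume that
\begin{equation}\label{eq:opt}
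1/2\le\OPT\le1.
\end{equation}
A run is abandoned if one of the bounds on computed quantities stated below fails, so the wrong scalings also take polynomial time.

\subsection{The $\gamma_2$ Norm, Trimming and Peeling}

The norm $\gamma_2(M)$ is the minimum of $\max_i\|u_i\|_2\cdot\max_j\|v_j\|_2$ over all vectors with $M_{ij}=\langle u_i,v_j\rangle$. It satisfies $\|M\|_\infty\le\gamma_2(M)$, with equality in rank one, and $\gamma_2(M\circ M')\le\gamma_2(M)\gamma_2(M')$. In particular, restricting to a rectangle does not increase it. Linear optimization over its unit ball is a semidefinite program.

A \emph{$\theta$-trim} of $R\times C$ is a subrectangle obtained by deleting at most $\theta|R|$ rows and at most $\theta|C|$ columns.

\begin{lemma}[Trimming]\label{lem:trim}
Let $L$ be a matrix on a rectangle, with rank at most $r$ and $\avg|L_{ij}|\le a$. For every $\theta\in(0,1)$ there is a $\theta$-trim on which $\gamma_2(L)\le2ra/\theta^2$.
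\end{lemma}
\begin{proof}
Apply John's theorem to the row space of $L$, normed by the average absolute value. It gives a factorization $L_{ij}=\langle u_i,v_j\rangle$, in dimension at most $r$, such that $\|u\|_2\le\avg_j|\langle u,v_j\rangle|\le\sqrt r\|u\|_2$ for all $u$. The first inequality gives $\avg_i\|u_i\|_2\le a$. The second, applied to a standard Gaussian vector $g$, gives
$$\avg_j\|v_j\|_2=\sqrt{\pi/2}\;\mathbb E\avg_j|\langle g,v_j\rangle|\le2r.$$
Delete the rows with $\|u_i\|_2>a/\theta$ and the columns with $\|v_j\|_2>2r/\theta$, and use Markov's inequality.
\end{proof}

\begin{lemma}[Peeling]\label{lem:peel}
Suppose a procedure returns a $\frac1{2\ell}$-trim of any given rectangle. With at most $\ell^2$ calls to it, we can partition $[n]\times[d]$ into at most $\ell^2$ rectangles, each contained in one of the returned trims.
\end{lemma}
\begin{proof}
Start with $R=[n]$. Call the procedure on $R\times[d]$, then on $R$ times the set of columns just deleted, and so on. The column set at least halves each time, so it is empty after at most $\ell$ calls. The returned trims $R_t\times C_t$ have column sets that partition $[d]$. Let $R'=\bigcap_tR_t$, so that $|R\setminus R'|\le|R|/2$. Output the rectangles $R'\times C_t$ and repeat with $R\setminus R'$ in place of $R$. There are at most $\ell$ repetitions.
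\end{proof}

\begin{fact}[Johnson--Lindenstrauss]\label{fact:jl}
Let $\Pi$ have $m$ rows and independent Gaussian entries of mean $0$ and variance $1/m$. If $\|u\|_2,\|v\|_2\le1$ and $0<\xi<1$, then $\Pr[|\langle\Pi u,\Pi v\rangle-\langle u,v\rangle|>\xi]\le4e^{-\xi^2m/8}$.
\end{fact}

A \emph{decomposition} of $X$ is an expression $X=\sum_{t=1}^h\omega_t\circ M_t$, where each $\omega_t$ is nonnegative of rank one and $\gamma_2(M_t)\le1$. Its \emph{size} is $h$ and its \emph{cost} is $\sum_tN(\omega_t)$. The cost is an upper bound on $N(X)$. Multiplying $X$ entrywise by a matrix $M$ preserves the size and multiplies the cost by at most $\gamma_2(M)$.

\begin{lemma}[Rounding]\label{lem:round}
Given a decomposition of $X$ with size $h$ and cost at most $c$, and $0<\xi<c$, we can find with high probability a matrix $\widetilde X$ of rank $O(h\ell c^2/\xi^2)$ with $N(X-\widetilde X)\le\xi$.
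\end{lemma}
\begin{proof}
By Fact~\ref{fact:jl} and a union bound, projecting a factorization of $M_t$ to $O(\ell c^2/\xi^2)$ dimensions gives $\widetilde M_t$ with $\|M_t-\widetilde M_t\|_\infty\le\xi/c$, with probability at least $1/2$. Repeat until this holds. Let $\widetilde X=\sum_t\omega_t\circ\widetilde M_t$. Multiplying by $\omega_t$ does not increase the rank, and $|X-\widetilde X|\le(\xi/c)\sum_t\omega_t$.
\end{proof}

\section{An Initial Approximation via Column Sampling}\label{sec:init}

\subsection{Column Sampling in an Arbitrary Norm}

The next algorithm is the uniform sampling scheme of \cite{CGKLPW17,SWZ19,MW21}. The idea of obtaining $\sqrt k$ from coefficient vectors of bounded $\ell_2$ norm appears in \cite{WY23}. We include a short proof that works in any norm.

\begin{theorem}[Column Sampling]\label{thm:css}
Let $\|\cdot\|$ be any norm on $\R^n$, let $h=\lfloor\log_2d\rfloor+1$, and let $L$ have rank at most $k$. By solving $\poly(d)\log(1/\gamma)$ regression problems in this norm, we can find a matrix $B$ spanned by at most $16kh$ columns of $A$ such that, with probability $1-\gamma$,
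$$\sum_j\|A_j-B_j\|\le5\sqrt k\,h\sum_j\|A_j-L_j\|.$$
\end{theorem}
\begin{proof}
Let $C$ be the set of remaining columns, initially $[d]$. Draw $s=16k$ independent uniform indices $j_1,\dots,j_s$ from $C$, fit every column in $C$ using these columns, and select the $\lceil|C|/2\rceil$ cheapest fits. Repeat this $O(\log(h/\gamma))$ times, keep the cheapest selection, and remove it from $C$. There are at most $h$ rounds. Put $e_j=\|A_j-L_j\|$. It suffices to show that one attempt costs at most $5\sqrt k\sum_je_j$ with probability at least $3/4$.

Fix $\xi>0$ and put $w_j=e_j+\xi$. Call $j$ \emph{good} if $L_j/w_j=\sum_{t=1}^sc_tL_{j_t}/w_{j_t}$ for some $c$ with $\|c\|_2\le1$. Draw one more uniform index $j_0$. Let $H$ be the orthogonal projection onto the row space of the matrix with columns $L_{j_t}/w_{j_t}$, for $0\le t\le s$. If $H_{00}\le1/2$, then $j_0$ is good: take $c_t=H_{t0}/(1-H_{00})$, for which $\|c\|_2^2=H_{00}/(1-H_{00})$. The trace of $H$ is at most $k$, so by exchangeability $\Pr[H_{00}>1/2]\le2k/(s+1)<1/8$. By Markov's inequality, at least half of $C$ is good with probability at least $3/4$.

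A good column is at distance at most
$$e_j+w_j\sum_t|c_t|\frac{e_{j_t}}{w_{j_t}}\le e_j+4\sqrt k\,(e_j+\xi)$$
from the span of the sample. Sum over the good columns. The algorithm does not depend on $\xi$, so we may let $\xi\to0$.
\end{proof}

\subsection{From $\ell_1$ to Rectangular Norms}

\begin{theorem}[Initial Approximation]\label{thm:init}
Under \eqref{eq:norm} and \eqref{eq:opt}, we can find in polynomial time, with high probability, a matrix $B$ of rank at most $16k\ell^3$ with $N(A-B)\le\alpha$, where $\alpha=\Theta(\kappa k^{3/2}\ell^6)$.
\end{theorem}
\begin{proof}
Let $L$ be an optimal solution. Consider a rectangle $R\times C$ with gauge $\Lambda$. On it, $L/\Lambda$ has rank at most $k$ and $\avg|A/\Lambda-L/\Lambda|\le\kappa$. Apply Theorem~\ref{thm:css} to $A/\Lambda$ with the $\ell_1$ norm, for which regression is a linear program. We obtain $\widetilde B$ of rank at most $16k\ell$ with $\avg|A/\Lambda-\widetilde B|\le5\sqrt k\,\ell\kappa$.

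The matrix $L/\Lambda-\widetilde B$ has rank at most $17k\ell$ and average absolute value at most $6\sqrt k\,\ell\kappa$. Let $\theta=1/(8\ell)$. By Lemma~\ref{lem:trim}, there is a $\theta$-trim $T$ on which its entries are at most $\rho=2^{14}\kappa k^{3/2}\ell^4$ in absolute value. Put $F=|A-\Lambda\circ\widetilde B|$ on $R\times C$. Then $F\le|A-L|+\rho\Lambda$ on $T$, so $N(F\circ\one_T)\le1+\rho$.

We do not know $T$, so we solve the following program over $x\in[0,1]^R$ and $y\in[0,1]^C$:
$$\text{minimize}\quad N\Big(\big(F_{ij}\max(0,1-x_i-y_j)\big)_{ij}\Big)\qquad\text{subject to}\quad\avg_ix_i\le\theta,\quad\avg_jy_j\le\theta.$$
It is convex because $N$ is monotone. The indicators of the rows and columns missing from $T$ show that its value is at most $1+\rho$. Keep the rows with $x_i\le1/4$ and the columns with $y_j\le1/4$. This gives a $\frac1{2\ell}$-trim $T'$ on which $1-x_i-y_j\ge1/2$. Hence $N(F\circ\one_{T'})\le3\rho$, with slack for numerical error.

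Run Lemma~\ref{lem:peel} with this procedure. On each of the resulting rectangles, let $B$ equal the corresponding $\Lambda\circ\widetilde B$. Summing over at most $\ell^2$ rectangles gives the theorem with $\alpha=3\rho\ell^2$.
\end{proof}

\section{$(1+\eps)$-Approximation in Polynomial Time}\label{sec:ptas}

The core of the algorithm is the following deterministic step, which improves a given solution $X_0$. Its output is not yet of low rank. Throughout, $\beta=5\ell^5$.

\begin{theorem}[Refinement]\label{thm:refine}
Assume \eqref{eq:norm}. Suppose we are given $A$ and $X_0$, an integer $r\geq 1$, and numbers $a,\nu>0$ and $\eta\in(0,1)$, such that $1/\eta$ is an integer and $N(A-X_0)\le\nu$. Algorithm~\ref{alg:refine} returns $X_1=X'+M'\circ X_0$ such that:
\begin{enumerate}
\item $\gamma_2(M')\le\beta$, and $X'$ has a decomposition of size at most $\ell^3/\eta$ and cost at most $b=O(\kappa^2ra\,\ell^{19}/\eta^6)$.
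\item $N(A-X_1)\le N(A-L)+5\eta\nu$ for every $L$ of rank at most $r$ with $N(L)\le a$.
\end{enumerate}
The running time is polynomial in $n$, $d$, $\kappa$, $r$, $1/\eta$, $a/\nu$ and $N(A)/\nu$.
\end{theorem}

In the next two subsections we fix these inputs and one such $L$, which is used only in the analysis. We set
$$\Gamma=128\kappa ra\ell^2/\eta^2,\qquad Q=2\ell^4/\eta^2,\qquad G=\kappa(2\ell Q)^2.$$

\subsection{Envelopes}

\paragraph{The Envelope of a Dual Vector.}
For $Y\in\calB$, let $\mu=|Y|\circ|A-X_0|/\nu$. By \eqref{eq:dual}, $\mu$ is a measure on the entries with total mass at most $1$. Let $p$ and $q$ be its row and column sums. Put row $i$ in class $s$ if $2^{-s}<p_i+1/n\le2^{1-s}$, and classify the columns in the same way using $q_j+1/d$. There are at most $\ell$ classes on each side. Their products partition $[n]\times[d]$ into at most $\ell^2$ rectangles, which we call \emph{blocks}. Define $V(Y)$ to be the sum of the gauges of the blocks.

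\begin{lemma}[$V(Y)$ Captures $L$]\label{lem:capture}
There is a set $P$, consisting of one subrectangle of each block, such that $\mu(P^c)\le\eta$ and $\gamma_2(L/V(Y))\le\Gamma$ on each of these subrectangles.
\end{lemma}
\begin{proof}
On each block, $L/V(Y)$ has rank at most $r$ and average absolute value at most $\kappa a$. Apply Lemma~\ref{lem:trim} with $\theta=\eta/(8\ell)$, and let $P$ be the union of the trims. This gives the bound $\Gamma$.

Within a row class $R$, the numbers $p_i+1/n$ differ by at most a factor of $2$. So any $\theta$ fraction of $R$ has $p$-mass at most $2\theta\sum_{i\in R}(p_i+1/n)$. Summed over the row classes, this is at most $4\theta$. Summed over all blocks, it is at most $4\ell\theta$. The columns contribute the same amount, so $\mu(P^c)\le8\ell\theta=\eta$.
\end{proof}

\paragraph{Merging Envelopes.}
The algorithm keeps a list $\calL$ of gauges. Their rectangles may overlap arbitrarily, so we replace the list by one matrix with disjoint rank-one parts.

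\begin{lemma}[Merging]\label{lem:merge}
Given a list $\calL$ of at most $Q$ gauges, we can compute a partition of $[n]\times[d]$ into at most $\ell^2$ rectangles and a positive matrix $W=W(\calL)$ with the following properties. On each part, $W$ is $G$ times the restriction of a gauge. Moreover, $W\ge\omega$ for every $\omega\in\calL$.
\end{lemma}
\begin{proof}
Consider a rectangle $R\times C$ with gauge $fg^T$. For $\omega=uv^T\in\calL$ with $u,v\ge0$, put $\bar u=\avg_{i\in R}u_i/f_i$ and $\bar v=\avg_{j\in C}v_j/g_j$. Then $\bar u\bar v\le\kappa N(\omega)\le\kappa$. Delete row $i$ if $u_i/f_i>2\ell Q\bar u$ for some member of the list, and delete columns by the same rule. By Markov's inequality and a union bound, this is a $\frac1{2\ell}$-trim. On it, every $\omega\in\calL$ is at most $Gfg^T$. Now apply Lemma~\ref{lem:peel}.
\end{proof}

\paragraph{Responding to a Dual Vector.}
Given $W=W(\calL)$ and $Y\in\calB$, let $D=\{(i,j):V(Y)_{ij}>2W_{ij}\}$. A \emph{response} is a triple $(M,M',z)$ with
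$$\gamma_2(M)\le4\beta\Gamma,\qquad\gamma_2(M')\le\beta,\qquad0\le z\le\one_D.$$
Its \emph{residual} is
$$Z=A-W\circ M-M'\circ X_0-z\circ(A-X_0).$$
The last term is the free erasure described in the introduction. A response minimizing $\langle Y,Z\rangle$ is found by solving two semidefinite programs and choosing each $z_{ij}$ separately.

\begin{lemma}[A Good Response Exists]\label{lem:response}
Some response has $\langle Y,Z\rangle\le N(A-L)+\eta\nu$.
\end{lemma}
\begin{proof}
Write $V=V(Y)$ and take $P$ from Lemma~\ref{lem:capture}. Intersecting the rectangles of $P$ with the parts of $W$ divides $P$ into at most $\ell^4$ rectangles. On each of them $V/W$ has the form $x_iy_j$ with $x,y>0$, and by \eqref{eq:norm} its entries differ by a factor of at most $\Delta^4$. So the numbers $x_i$ meet at most $4\ell$ dyadic intervals $[\xi,2\xi)$. For each such interval, keep the rectangle formed by its rows and the columns with $\xi y_j\le2$.

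Let $U\subseteq P$ be the union of the kept rectangles. They are disjoint, and there are at most $4\ell^5$ of them. We have $V/W\le4$ on $U$ and $V/W>2$ on $P\setminus U$. Define
$$M=(L/W)\circ\one_U,\qquad M'=\one_{U^c},\qquad z=\one_{P\setminus U}.$$
On each kept rectangle, $L/W=(L/V)\circ(V/W)$ and the second factor has rank one, so $\gamma_2(L/W)\le4\Gamma$ there. Summing over the rectangles gives $\gamma_2(M)\le4\beta\Gamma$. Similarly $\gamma_2(M')\le1+4\ell^5\le\beta$. Since $P\setminus U\subseteq D$, this triple is a response.

Its residual equals $A-L$ on $U$, zero on $P\setminus U$, and $A-X_0$ outside $P$. By \eqref{eq:dual},
$$\langle Y,Z\rangle\le\langle|Y|,|A-L|\rangle+\nu\,\mu(P^c)\le N(A-L)+\eta\nu.\qedhere$$
\end{proof}

\subsection{Refinement Algorithm and Analysis}

The matrix $W\circ M$ has a decomposition with one term for each part of $W$. Its cost is at most
$$b:=\ell^2\cdot G\cdot4\beta\Gamma=O(\kappa^2ra\,\ell^{19}/\eta^6).$$
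Hence, by \eqref{eq:norm}, every residual has Frobenius norm at most
$$\zeta:=\Delta\big(N(A)+b+\beta N(X_0)+\nu\big).$$

\begin{algorithm}[h]
\caption{Improving a solution $X_0$ while learning an envelope.}\label{alg:refine}
\begin{algorithmic}
\Procedure{Refine}{$A,X_0,r,a,\nu,\eta$}
\State $\calL\gets\{\text{the all-ones matrix}\}$, \quad $\tau\gets\lceil(\zeta/(\eta\nu))^2\rceil$
\For{each of $\ell/\eta$ phases}
\State $W\gets W(\calL)$, \quad $Y_1\gets0$
\For{$t=1\to\tau$}
\State $D_t\gets\{(i,j):V(Y_t)_{ij}>2W_{ij}\}$
\State $(M_t,M_t',z_t)\gets$ a response minimizing $\langle Y_t,Z\rangle$, with residual $Z_t$
\State $Y_{t+1}\gets$ the Euclidean projection of $Y_t+Z_t/(\zeta\sqrt\tau)$ onto $\calB$
\EndFor
\State $\calH\gets$ the set of entries that lie in $D_t$ for at least $\eta\tau$ values of $t$
\State Cover $\calH$ greedily by sets $D_t$. For each chosen $t$, add the gauges forming $V(Y_t)$ to $\calL$.
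\EndFor
\State $X'\gets$ the average of $W\circ M_t$, and $M'\gets$ the average of $M_t'$, over all phases and steps
\State \Return $X'+M'\circ X_0$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
\emph{The list stays short.} The all-ones matrix is a gauge by our normalization. Every entry of $\calH$ lies in an $\eta$ fraction of the sets $D_t$, so each greedy choice covers at least an $\eta$ fraction of the uncovered entries. Since $nd\,e^{-\ell}<1$, at most $\ell/\eta$ sets are chosen in a phase. Thus $|\calL|\le1+(\ell/\eta)^2\ell^2\le Q$ at all times, and Lemma~\ref{lem:merge} applies.

\emph{The decomposition.} Within a phase $W$ is fixed, so the average of $W\circ M_t$ has a decomposition of size at most $\ell^2$ and cost at most $b$. Averaging over the $\ell/\eta$ phases gives size at most $\ell^3/\eta$ and cost at most $b$. Also $\gamma_2(M')\le\beta$ by convexity. This proves item 1.

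\emph{The average residual is small.} By \eqref{eq:norm}, every $Y\in\calB$ has $\|Y\|_F\le\|Y\|_1\le1$. We use the standard analysis of online gradient ascent \cite{Zin03}. Let $\lambda=1/(\zeta\sqrt\tau)$ and $Y\in\calB$. Projection onto $\calB$ does not increase the distance to $Y$, so
$$\|Y_{t+1}-Y\|_F^2\le\|Y_t-Y\|_F^2-2\lambda\langle Y-Y_t,Z_t\rangle+\lambda^2\zeta^2.$$
Summing over $t$ gives $\sum_t\langle Y-Y_t,Z_t\rangle\le\zeta\sqrt\tau\le\tau\eta\nu$. Maximizing over $Y$ and using Lemma~\ref{lem:response}, we find that in every phase
\begin{equation}\label{eq:regret}
N\Big(\avg_tZ_t\Big)\le\avg_t\langle Y_t,Z_t\rangle+\eta\nu\le N(A-L)+2\eta\nu.
\end{equation}

\emph{Each entry is rarely erased.} Let $\Omega$ be the entrywise maximum of the members of $\calL$. It starts at $1$, never decreases, and never exceeds $\Delta$. Suppose $(i,j)\in\calH$ in some phase. Then one of the chosen envelopes has $V(Y_t)_{ij}>2W_{ij}\ge2\Omega_{ij}$, so $\Omega_{ij}$ doubles at the end of that phase. Each entry therefore lies in $\calH$ in at most $\ell$ phases, which is an $\eta$ fraction of all phases. In any other phase, the average of $z_t$ at that entry is at most $\eta$. So the average $\bar z$ of the $z_t$ over all phases and steps satisfies $0\le\bar z\le2\eta$.

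\emph{Conclusion.} Let $\bar Z$ be the average of all residuals. Then $A-X_1=\bar Z+\bar z\circ(A-X_0)$. By \eqref{eq:regret} and monotonicity,
$$N(A-X_1)\le N(A-L)+2\eta\nu+2\eta\nu.$$
The remaining $\eta\nu$ in item 2 absorbs the numerical errors. Since $N(X_0)\le N(A)+\nu$, the number of steps $\tau$ is polynomial in the stated parameters.
\end{proof}

\subsection{Proof of the Main Theorem}

By Lemma~\ref{lem:gauge}, Theorem~\ref{thm:main} is the case $\kappa=4$ of the following statement.

\begin{theorem}[All Rectangular Norms]\label{thm:general}
Fix $\delta\in(0,1]$, and let $N$ be $\kappa$-rectangular. In $\poly(nd\kappa/\eps)$ time we can find, with probability $0.99$, a matrix $\widehat A$ of rank at most $\kappa^7k^{5+\delta}\eps^{-15}\ell^{O(1/\delta)}$ with $N(A-\widehat A)\le(1+\eps)\OPT$.
\end{theorem}
\begin{proof}
Normalize as in Section~\ref{sec:gauge}, and obtain $B$ and $\alpha$ from Theorem~\ref{thm:init}. Let $L^*$ be an optimal solution, and put $A'=A-B$ and $L=L^*-B$. Then $N(A'-L)=\OPT\le1$, the rank of $L$ is at most $r=17k\ell^3$, and $N(L)\le a=2\alpha$. Set
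$$S=\lceil20/\delta\rceil,\qquad1/\eta=\big\lceil\max(60/\eps,\,10\alpha^{1/S})\big\rceil,\qquad X_0=0,\qquad\nu_0=\alpha.$$
For $s=0,1,\dots,S$, compute
$$X_{s+1}=\textsc{Refine}(A',X_s,r,a,\nu_s,\eta),\qquad\nu_{s+1}=1+5\eta\nu_s.$$
Round $X_{S+1}$ to $\widetilde X$ by Lemma~\ref{lem:round} with $\xi=\eps/4$, and output $\widehat A=B+\widetilde X$.

\emph{Error.} By induction and Theorem~\ref{thm:refine}, $N(A'-X_s)\le\nu_s$ for every $s$, so each call is valid. Moreover $\nu_S\le1/(1-5\eta)+(5\eta)^S\alpha\le3$. The last call therefore gives $N(A'-X_{S+1})\le\OPT+15\eta\le\OPT+\eps/4$. Using \eqref{eq:opt},
$$N(A-\widehat A)\le\OPT+\eps/2\le(1+\eps)\OPT.$$

\emph{Rank.} Each call adds at most $\ell^3/\eta$ terms to the decomposition, and turns a cost of $c$ into a cost of at most $b+\beta c$. So $X_{S+1}$ has a decomposition of size at most $(S+1)\ell^3/\eta$ and cost at most $2\beta^Sb$. By Lemma~\ref{lem:round}, the rank of $\widetilde X$ is at most
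$$\kappa^4r^2\alpha^2\,\eta^{-13}\,\eps^{-2}\,\ell^{O(S)}.$$
Here $r^2\alpha^2=O(\kappa^2k^5\ell^{18})$ and $\eta^{-13}=O(\eps^{-13}\alpha^{13/S})$. The choice of $S$ gives $\alpha^{13/S}=O(\kappa k^\delta\ell^4)$. Adding the rank of $B$ gives the stated bound.

\emph{Running time.} Every $\nu_s$ is at least $1$, and $N(A')\le\alpha$, so each call takes polynomial time. The only random steps are Theorem~\ref{thm:init} and the final rounding.
\end{proof}

\begin{corollary}[Convex Losses]\label{cor:loss}
Fix $p\ge1$. Let $\varphi$ be even, convex, and zero only at $0$, with $\varphi(ct)\le c^p\varphi(t)$ for all $c\ge1$. Then Theorem~\ref{thm:main} also holds for the loss $\Phi(E)=\sum_{i,j}\varphi(E_{ij})$, up to factors depending on $p$.
\end{corollary}
\begin{proof}
Let $E^*$ be an optimal residual, and let $E'$ be the residual of the rank-$k$ SVD. Then $\|E'\|_\infty\le\|E^*\|_F\le\sqrt{nd}\,\|E^*\|_\infty$, so $\Phi(E^*)\le\Phi(E')\le(nd)^{1+p/2}\Phi(E^*)$. If $E'=0$ we are done. Otherwise, polynomially many guesses include a value $v$ with $\Phi(E^*)\le v\le(1+\eps)\Phi(E^*)$.

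The Orlicz norm $N(E)=\inf\{t>0:\Phi(E/t)\le v\}$ is monotone and column-symmetric, and $N(E^*)\le1$. Theorem~\ref{thm:main} gives a residual $E$ with $N(E)\le1+\eps$. Hence $\Phi(E)\le(1+\eps)^pv\le(1+\eps)^{p+1}\Phi(E^*)$. Now rescale $\eps$.
\end{proof}

\appendix
\section{Lower Bound for Norms That Are Not Monotone}\label{app:lb}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $\xi=\sqrt{8\ln(40n^2(Q+1))/k}$, so that the claimed factor is $1/(2\xi)$. Fix the random choices of the algorithm and run it with the Euclidean norm. Let $\widehat A$ be its output, and let $H$ be the orthogonal projection onto the orthogonal complement of the column span of $\widehat A$. Then
\begin{equation}\label{eq:euclid}
\sum_j\|e_j-\widehat A_j\|_2\ge\sum_j\|He_j\|_2\ge\sum_j\|He_j\|_2^2=\mathrm{tr}\,H\ge n/2.
\end{equation}
The zero matrix has cost $n$. So if $\xi\ge1$, the Euclidean norm already proves the theorem. Assume $\xi<1$.

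Let $\Pi\in\R^{k\times n}$ be Gaussian as in Fact~\ref{fact:jl}, and put $s_j=(e_j-\Pi^T\Pi e_j)/\xi$. Let $\|\cdot\|_\Pi$ be the norm whose unit ball $K$ is the convex hull of the Euclidean unit ball and the points $\pm s_1,\dots,\pm s_n$. In this norm, every column of $I-\Pi^T\Pi$ has length at most $\xi$. Hence $\OPT\le\xi n$.

Suppose $x\ne0$ satisfies $|\langle x,s_j\rangle|\le\|x\|_2$ for all $j$. Then the linear functional $x/\|x\|_2$ is at most $1$ on $K$, so $\|x\|_\Pi\ge\|x\|_2$. The reverse inequality holds because $K$ contains the Euclidean ball. By Fact~\ref{fact:jl} and a union bound over $j$, every fixed $x$ therefore has $\|x\|_\Pi=\|x\|_2$, except with probability $4ne^{-\xi^2k/8}$.

Apply this to the columns of the queries made in the Euclidean run, and to the columns of $I-\widehat A$. These are at most $n(Q+1)$ vectors, and they do not depend on $\Pi$. With probability at least $0.9$, all of them keep their Euclidean length. In that case the algorithm, run with $\|\cdot\|_\Pi$, receives the same answers and returns the same $\widehat A$. By \eqref{eq:euclid}, its cost is at least $n/2\ge\OPT/(2\xi)$.

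This holds for every fixing of the algorithm's random choices. By averaging, there is a single $\Pi$ for which it holds with probability at least $0.9$ over those choices.
\end{proof}

\begin{thebibliography}{BBBKLW19}

\bibitem[ABH26]{ABH26} P. Anderson, A. Bakshi and S. B. Hopkins. Entrywise low-rank approximation and matrix $p\to q$ norms via global correlation rounding. arXiv:2604.22699, 2026.

\bibitem[ALSV13]{ALSV13} N. Alon, T. Lee, A. Shraibman and S. Vempala. The approximate rank of a matrix and its algorithmic applications. In \emph{STOC}, 2013.

\bibitem[ANNRW17]{ANNRW17} A. Andoni, H. L. Nguyen, A. Nikolov, I. Razenshteyn and E. Waingarten. Approximate near neighbors for general symmetric norms. In \emph{STOC}, 2017.

\bibitem[BBBKLW19]{BBBKLW19} F. Ban, V. Bhattiprolu, K. Bringmann, P. Kolev, E. Lee and D. P. Woodruff. A PTAS for $\ell_p$-low rank approximation. In \emph{SODA}, 2019.

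\bibitem[BF87]{BF87} I. B\'ar\'any and Z. F\"uredi. Computing the volume is difficult. \emph{Discrete and Computational Geometry}, 2, 1987.

\bibitem[BRW21]{BRW21} A. Bhaskara, A. K. Ruwanpathirana and M. Wijewardena. Additive error guarantees for weighted low rank approximation. In \emph{ICML}, 2021.

\bibitem[CGKLPW17]{CGKLPW17} F. Chierichetti, S. Gollapudi, R. Kumar, S. Lattanzi, R. Panigrahy and D. P. Woodruff. Algorithms for $\ell_p$ low-rank approximation. In \emph{ICML}, 2017.

\bibitem[CS19]{CS19} D. Chakrabarty and C. Swamy. Approximation algorithms for minimum norm and ordered optimization problems. In \emph{STOC}, 2019.

\bibitem[GLS88]{GLS88} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[GV18]{GV18} N. Gillis and S. A. Vavasis. On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation. \emph{Mathematics of Operations Research}, 43, 2018.

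\bibitem[Loz69]{Loz69} G. Ya. Lozanovskii. On some Banach lattices. \emph{Siberian Mathematical Journal}, 10, 1969.

\bibitem[LS09]{LS09} T. Lee and A. Shraibman. An approximation algorithm for approximation rank. In \emph{CCC}, 2009.

\bibitem[MW21]{MW21} A. V. Mahankali and D. P. Woodruff. Optimal $\ell_1$ column subset selection and a fast PTAS for low rank approximation. In \emph{SODA}, 2021. arXiv:2007.10307.

\bibitem[SWYZZ19]{SWYZZ19} Z. Song, R. Wang, L. F. Yang, H. Zhang and P. Zhong. Efficient symmetric norm regression via linear sketching. In \emph{NeurIPS}, 2019.

\bibitem[SWZ17]{SWZ17} Z. Song, D. P. Woodruff and P. Zhong. Low rank approximation with entrywise $\ell_1$-norm error. In \emph{STOC}, 2017.

\bibitem[SWZ19]{SWZ19} Z. Song, D. P. Woodruff and P. Zhong. Towards a zero-one law for column subset selection. In \emph{NeurIPS}, 2019.

\bibitem[WY23]{WY23} D. P. Woodruff and T. Yasuda. New subset selection algorithms for low rank approximation: offline and online. In \emph{STOC}, 2023. arXiv:2304.09217.

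\bibitem[Zin03]{Zin03} M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.

\end{thebibliography}

\end{document}
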